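\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Rational Chebyshev varieties and the asymptotic sharpness of Miyaoka's inequality for surfaces in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Miyaoka's inequality bounds a weighted count of the log canonical singularities on a surface of degree $d$ in $\PP^3$ by $\frac23d(d-1)^2$. We show that this bound is asymptotically sharp: in every degree it is attained, up to $O(d^2)$, by a surface with only cusps and ordinary triple points. The surfaces are analogues of Chebyshev varieties in which a rational function with few critical values replaces the Chebyshev polynomial. We characterize their singular points by congruences and count them by discrete orthogonality. The same method improves the asymptotic lower bounds of Labs for $A_j$-singularities, for all $j\geq3$, and raises Chmutov's constant for nodal hypersurfaces in $\PP^4$ from $7/18$ to $5/12$.
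\end{abstract}

\section{Introduction}

The Chebyshev polynomial $T_m$ has $m-1$ simple critical points but at most two critical values. A variety written in terms of Chebyshev polynomials therefore tends to have many singular points, and these can be listed explicitly. Dencker and Erb \cite{DE} use this for multivariate interpolation. They show that the singular points of the Chebyshev variety $\pm T_{m_1}(x_1)=\ldots=\pm T_{m_n}(x_n)$ lie on two interlacing grids, selected by a parity condition on the indices, and they study these grids by means of a discrete orthogonality structure.

\medskip

In algebraic geometry, it is a classical problem to determine how singular a hypersurface of degree $d$ can be. For surfaces in $\PP^3$ and large $d$, the best known restriction is the inequality of Miyaoka \cite{Mi}, extended to log canonical singularities in \cite{KNS,Wa,Lan}. It assigns a weight to each singular point and bounds the total weight by $\frac23d(d-1)^2$. In particular, a surface has asymptotically at most $\frac49d^3$ nodes, $\frac14d^3$ cusps or $\frac2{27}d^3$ ordinary triple points, see \cite{Labs,EPS}.

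The standard constructions in large degree use separated variables. Chmutov \cite{Ch} added a Chebyshev polynomial to a bivariate folding polynomial and obtained about $\frac5{12}d^3$ nodes. From two folding polynomials he obtained about $\frac7{18}d^4$ nodes in $\PP^4$. Labs \cite{Labs} replaced the Chebyshev polynomial by Belyi polynomials and obtained about
\begin{equation}\label{eq:labs}
\frac{3j+2}{6j(j+1)}\,d^3
\end{equation}
singularities of type $A_j$. The later variants \cite{BLS,Es1,Es2} have real singularities or better lower order terms, but the same leading constants for fixed $j$. These surfaces reach $15/16$ of Miyaoka's bound for nodes and $8/9$ of it for cusps, and the quotient tends to $3/4$ as $j\to\infty$. We know of no earlier family, with any mixture of singularities, for which the quotient tends to $1$ as $d\to\infty$.

\medskip

Our aim is to decide whether the constant $\frac23$ in Miyaoka's inequality can be lowered for surfaces in $\PP^3$. We show that it cannot. To this end we describe, in terms resembling those in \cite{DE}, the singular points of the variety
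\[f(x_1)\cdots f(x_n)=1,\]
where $f$ is a rational function of degree $d$ and $x_1,\ldots,x_n$ are the roots of a binary form of degree $n$. This is a hypersurface of degree $d$ in $\PP^n$. The use of functions with few critical values goes back to Chmutov, and their combinatorial construction for this purpose to Labs.

\medskip

The hypersurfaces and two associated point sets are defined in Section~\ref{sec:sets}. In Section~\ref{sec:char} we show that these sets form the singular locus. Section~\ref{sec:data} supplies the rational functions, and Section~\ref{sec:orth} the orthogonality relation by which the singular points are counted.

\medskip

The main result is Theorem~\ref{thm:main} in Section~\ref{sec:main}: the largest total weight in degree $d$ is $\frac23d^3+O(d^2)$. In the same section, Theorem~\ref{thm:Aj} improves \eqref{eq:labs} for every $j\geq3$, and Theorem~\ref{thm:P4} gives $\frac5{12}d^4+O(d^3)$ nodes in $\PP^4$. Section~\ref{sec:ex} contains explicit equations and explains the origin of the extremal example.

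\section{General notation}

We work over $\mathbb{C}$. The cardinality of a set $X$ is $\#X$, and $[t^n]P$ is the coefficient of $t^n$ in a polynomial $P$. For a rational function $f$ and $a\in\PP^1$, the ramification index of $f$ at $a$ is denoted by $e_a$. The point $a$ is \emph{critical} if $e_a\geq2$.

A surface singularity is of type $A_j$ if it is locally given by $xy=z^{j+1}$. The type $A_2$ is called a \emph{cusp}. The singularity $x^3+y^3+z^3=0$ is an \emph{ordinary triple point}. In any dimension, a \emph{node} is a hypersurface singularity with nondegenerate quadratic part.

Let $p$ be a log canonical singular point of a normal surface $S\subset\PP^3$, with Milnor number $\mu_p$ and local fundamental group $G_p$. We set
\[w(p)=\mu_p+1-\frac1{\#G_p},\qquad w(S)=\sum_pw(p),\]
where $1/\infty=0$. A point of type $A_j$ has weight $j(j+2)/(j+1)$, so that a cusp has weight $8/3$. An ordinary triple point is simple elliptic, hence log canonical, and has weight $9$.

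The orbifold Euler number of $S$ is $\eorb(S)=e(S)-\sum_p(1-1/\#G_p)$. We use the following form of \emph{Miyaoka's inequality} \cite{Mi,KNS,Wa,Lan}. If $S$ is a normal projective surface with log canonical singularities such that $K_S$ is nef and has an effective multiple, then $K_S^2\leq3\eorb(S)$. For $S\subset\PP^3$ of degree $d\geq4$ we have
\begin{equation}\label{eq:chern}
K_S^2=d(d-4)^2,\qquad \eorb(S)=d^3-4d^2+6d-w(S),
\end{equation}
and the inequality becomes
\begin{equation}\label{eq:miy}
w(S)\leq\tfrac23\,d(d-1)^2.
\end{equation}

Permutations are composed from right to left. For a permutation $\sigma$ of $d$ letters, $\ind\sigma$ is $d$ minus the number of its cycles, fixed points included. A tuple $(\sigma_1,\ldots,\sigma_r)$ of such permutations is a \emph{planar datum of degree $d$} if it generates a transitive group and
\[\sigma_1\cdots\sigma_r=1,\qquad \ind\sigma_1+\ldots+\ind\sigma_r=2d-2.\]
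We will need \emph{Riemann's existence theorem} in the following form, see \cite[Chapter~1]{LZ}. For every planar datum and all distinct $b_1,\ldots,b_r\in\PP^1$, there is a rational function of degree $d$ whose ramification indices over $b_i$ are the cycle lengths of $\sigma_i$ and which has no other critical values.

\section{The varieties and their point sets}\label{sec:sets}

Let $n\geq3$. We regard $\PP^n$ as the space of nonzero binary forms of degree $n$ up to scalars. Equivalently, its points are the effective divisors
\[D=\sum_am_a[a],\qquad \sum_am_a=n,\]
on $\PP^1$. Sums and products over $a$ will always run over the \emph{distinct} points of $D$.

Let $f=u/v$, where $u,v$ are coprime binary forms of degree $d$. Throughout, we assume that \emph{all poles of $f$ are simple}. For a binary form $c=\prod_{i=1}^n(\beta_iX-\alpha_iY)$ we define
\begin{equation}\label{eq:F}
F(c)=\prod_{i=1}^nu(\alpha_i,\beta_i)-\prod_{i=1}^nv(\alpha_i,\beta_i).
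\end{equation}
Up to a common sign, the two products are the resultants $\Res(c,u)$ and $\Res(c,v)$. Hence $F$ is a form of degree $d$ in the coefficients of $c$. It does not vanish at $n[a]$ if $a$ is a zero of $f$. Therefore
\[\C^n_f=\{\,D\in\PP^n\mid F(D)=0\,\}\]
is a hypersurface of degree $d$. We call it a \emph{rational Chebyshev variety}.

We single out two subsets of $\C^n_f$. The first consists of divisors that meet the zeros and poles of $f$:
\[Z^n_f=\Big\{\,D\ \Big|\ D\text{ contains at least two distinct poles and }\sum_{f(a)=0}e_a\geq2\,\Big\}.\]
The second consists of divisors supported on critical points:
\[N^n_f=\Big\{\,D\ \Big|\ f(a)\notin\{0,\infty\}\text{ and }m_a<e_a\text{ for all }a,\quad\prod_af(a)^{m_a}=1\,\Big\}.\]
If the critical values involved are roots of unity, the last condition is a congruence on their exponents. The set $N^n_f$ is the counterpart of the interlacing grids in \cite{DE}.

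\section{Characterization of the singular points}\label{sec:char}

We use the usual charts of a symmetric product. Let $D=\sum m_a[a]$, and choose for each $a$ a holomorphic coordinate $t_a$ on $\PP^1$ centered at $a$. A divisor close to $D$ has $m_a$ points close to $a$, with coordinates $t_{a,1},\ldots,t_{a,m_a}$. Let $s_{a,1},\ldots,s_{a,m_a}$ be their elementary symmetric functions. Then the $s_{a,l}$ form a holomorphic coordinate system on $\PP^n$ centered at $D$. We write $p_{a,e}$ for the power sum $\sum_it_{a,i}^e$, expressed as a polynomial in the $s_{a,l}$.

\begin{theorem}\label{thm:char}
Let $D=\sum m_a[a]\in\C^n_f$.
\begin{enumerate}[a)]
\item If $D$ contains a zero or a pole of $f$, then it contains both. Near $D$, the hypersurface has the equation
\[\prod_{f(a)=0}y_a^{e_a}=\prod_{f(a)=\infty}y_a,\]
where the $y_a$ are distinct members of a coordinate system centered at $D$.
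\item Otherwise, for a suitable choice of the $t_a$, it has the equation $\sum_ap_{a,e_a}=0$.
\item The singular locus of $\C^n_f$ is $Z^n_f\cup N^n_f$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) The first product in \eqref{eq:F} vanishes at $D$ if and only if $D$ contains a zero, and the second if and only if $D$ contains a pole. Since $F(D)=0$, both vanish.

Near a zero $a$, the form $u$ is $t_a^{e_a}$ times a unit. Near a pole $a$, the form $v$ is $t_a$ times a unit. Put $y_a=s_{a,m_a}=\prod_it_{a,i}$. Then
\[F=\varepsilon_1\prod_{f(a)=0}y_a^{e_a}-\varepsilon_2\prod_{f(a)=\infty}y_a\]
with units $\varepsilon_1,\varepsilon_2$. We divide by $\varepsilon_1$ and absorb $\varepsilon_2/\varepsilon_1$ into the coordinate $y_a$ of one pole.

b) The function $\log(f/f(a))$ vanishes to order $e_a$ at $a$. Hence we can choose $t_a$ such that $f=f(a)\exp(t_a^{e_a})$. As $F(D)=0$, we have $\prod_af(a)^{m_a}=1$. Thus $F$ is a unit times $\exp(\sum_ap_{a,e_a})-1$, and so a unit times $\sum_ap_{a,e_a}$.

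c) In a), the two monomials involve different variables. The point is therefore singular if and only if both have degree at least two, that is, $D\in Z^n_f$.

In b), give $s_{a,l}$ the weight $l$. Then $p_{a,e}$ is weighted homogeneous of weight $e$, so its only possible linear term is a multiple of $s_{a,e}$. By Newton's identities, this term is present if and only if $e\leq m_a$. Different points $a$ contribute different variables. Hence $D$ is singular if and only if $m_a<e_a$ for all $a$, that is, $D\in N^n_f$.
\end{proof}

For surfaces, the theorem gives a complete list.

\begin{corollary}\label{cor:list}
The singular points of $\C^3_f$ are the following divisors.
\begin{enumerate}[i)]
\item $[a]+[p]+[p']$, where $a$ is a critical zero and $p\neq p'$ are poles. The type is $A_{e_a-1}$.
\item $[a]+[a']+[a'']$, where $a,a',a''$ are distinct critical points with $f(a)f(a')f(a'')=1$. The local equation is $x^{e_a}+y^{e_{a'}}+z^{e_{a''}}=0$.
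\item $2[a]+[a']$, where $a\neq a'$ are critical, $e_a\geq3$ and $f(a)^2f(a')=1$. If $e_a=3$, the type is $A_{e_{a'}-1}$.
\item $3[a]$, where $e_a\geq4$ and $f(a)^3=1$.
\end{enumerate}
In particular, $\C^3_f$ is a normal surface.
\end{corollary}

\begin{proof}
Item i) lists $Z^3_f$, and ii)--iv) list $N^3_f$. The local equations in i) and ii) are those of Theorem~\ref{thm:char}. In iii) with $e_a=3$, we have $p_{a,3}=s_{a,1}(s_{a,1}^2-3s_{a,2})$. The two factors can be taken as coordinates $x,y$, and the equation becomes $xy+z^{e_{a'}}=0$. The list is finite, and a surface in $\PP^3$ with finitely many singular points is normal.
\end{proof}

The points in i) are those of the classical surfaces of Rohn's type, in which a power is set equal to a product of planes, cf.\ \cite[Section~1]{Labs}. The gain comes from the points in ii).

\section{The ramification data}\label{sec:data}

We prescribe a few fibers of $f$ and move the remaining ramification to values at which it does no harm.

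\begin{lemma}\label{lem:pad}
Let $(\sigma_1,\ldots,\sigma_r)$ be a planar datum of degree $d_0\leq d$, and let $b_1,\ldots,b_r$ be distinct algebraic numbers. For each $i$, let $\lambda_i$ be a partition of $d_0$ obtained by splitting the cycle lengths of $\sigma_i$ into parts in any way. Then there is a rational function $f$ of degree $d$ with simple poles and the following properties.
\begin{enumerate}[a)]
\item The ramification indices over $b_i$ are the parts of $\lambda_i$ and $d-d_0$ further ones.
\item The other critical values are algebraically independent over $\mathbb{Q}$.
\end{enumerate}
\end{lemma}

We call the critical values in b) \emph{free}. A product of nonzero critical values with at least one free factor is transcendental, and so differs from $1$. Therefore, no divisor in $N^n_f$ contains a point with a free critical value.

\begin{proof}
For $1\leq h<\ell$ we have
\[(1,\ldots,\ell)=(1,\ldots,h)(h+1,\ldots,\ell)\cdot(h,\ell).\]
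Thus we can split a cycle of $\sigma_i$ into two if we insert a transposition after $\sigma_i$ in the tuple. This preserves the product, the sum of the indices and the transitivity. Further, appending the transposition $(d_0,d_0+1)$ twice gives a planar datum of degree $d_0+1$. We repeat both operations as needed. Then we apply Riemann's existence theorem, assigning algebraically independent complex numbers to the new transpositions. The value $\infty$ is not assigned, so the poles are simple.
\end{proof}

\begin{proposition}\label{prop:data}
There are rational functions of degree $d$ with simple poles and the following critical points. In each case, all critical points that are not listed have free values.
\begin{enumerate}[a)]
\item For $d\geq4$ and any integer $0\leq h\leq(d-4)/3$: exactly $h$ points of index $3$ over each of $0$, $1$ and $-1$.
\item For fixed $k\geq4$ and large $d$: $d/k+O(1)$ points of index $k$ over $0$, $d/2+O(1)$ points of index $2$ over $2$, and $\gamma_kd+O(1)$ points of index $k$ over $1/4$. Here
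\[\gamma_4=\frac14,\qquad\gamma_k=\frac{k+2}{2k^2}\quad\text{for }k\geq5.\]
\item For $d\geq3$, with $\zeta=e^{\pi\mathrm{i}/4}$: $\lfloor d/2\rfloor$ points of index $2$ over each of $\zeta$ and $\mathrm{i}\zeta$, and $\lfloor(d-1)/2\rfloor$ points of index $2$ over each of $-\zeta$ and $-\mathrm{i}\zeta$. There are no other critical points.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Let $m=\lfloor(d-1)/3\rfloor$ and $d_0=3m+1$. We set
\[\sigma=\prod_{i=0}^{m-1}(3i+1,3i+2,3i+3),\qquad\tau=\prod_{i=0}^{m-1}(3i+2,3i+3,3i+4).\]
These generate a transitive group, and
\[\sigma\tau=(1,2)\,(3m,3m+1)\prod_{i=1}^{m-1}(3i,3i+2,3i+1).\]
Each of the three permutations has index $2m$, and $6m=2d_0-2$. Thus $(\sigma,\tau,(\sigma\tau)^{-1})$ is a planar datum. Each entry has at least $m-1\geq h$ cycles of length $3$. We keep $h$ of them, split all other cycles into ones, and apply Lemma~\ref{lem:pad}.

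\medskip

b) First let $k=4$, $r=\lfloor d/4\rfloor$ and $d_0=4r$. We set
\[\sigma=\prod_{i=0}^{r-1}(4i+1,4i+2,4i+3,4i+4),\qquad\tau=\prod_{i=0}^{r-1}(4i+1,4i+3)\prod_{i=0}^{r-2}(4i+4,4i+6).\]
These generate a transitive group, and
\[\sigma\tau=(2,3)\,(4r-3,4r)\prod_{i=0}^{r-2}(4i+1,4i+4,4i+7,4i+6).\]
The indices are $3r$, $2r-1$ and $3r-1$, with sum $2d_0-2$. We apply Lemma~\ref{lem:pad} to $(\sigma,\tau,(\sigma\tau)^{-1})$ and the values $0,2,1/4$, splitting the two transpositions of $\sigma\tau$ into ones.

Now let $k\geq5$. Let $r$ be the largest even integer with $d_0=rk\leq d$, and let $\sigma$ be a product of $r$ disjoint $k$-cycles. We choose a tree whose vertices are these cycles. For even $k$ we take a path. For odd $k$ we take a tree with all degrees equal to $1$ or $3$. Such a tree is obtained from a single edge by repeatedly attaching two new leaves to a leaf.

In a cycle that has degree $\delta$ in the tree, we assign the first $\delta$ letters to the incident edges. Each edge then defines a transposition. Let $\tau_1$ be the product of these $r-1$ disjoint transpositions. We group the remaining letters of each cycle into consecutive pairs $(x,\sigma x)$. A letter is left over only at the two ends of the path, when $k$ is even. Let $\tau_2$ be the product of the $L$ transpositions so obtained. The involution $\tau=\tau_1\tau_2$ has at most two fixed points, so
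\[\ind\tau=r-1+L=d_0/2+O(1).\]

Multiplication by a transposition that connects two different cycles merges them. Since we started from a tree, $\sigma\tau_1$ is a $d_0$-cycle. It agrees with $\sigma$ on the letters moved by $\tau_2$. Each further multiplication on the right by a pair $(x,\sigma x)$ therefore removes $\sigma x$ from the long cycle and makes it a fixed point. Hence $\sigma\tau$ has $L$ fixed points and one cycle of length
\[d_0-L=d\,(1/2+1/k)+O(1).\]
The sum of the three indices is
\[(d_0-r)+(r-1+L)+(d_0-L-1)=2d_0-2,\]
and the tree ensures transitivity. We apply Lemma~\ref{lem:pad} to $(\sigma,\tau,(\sigma\tau)^{-1})$ and the values $0,2,1/4$, splitting the long cycle into as many parts $k$ as possible and ones.

\medskip

c) On $\mathbb{Z}/d$, let $\alpha(x)=-x$ and $\beta(x)=1-x$. These involutions generate a transitive group and have the indices $\lfloor(d-1)/2\rfloor$ and $\lfloor d/2\rfloor$. Thus $(\beta,\beta,\alpha,\alpha)$ is a planar datum, and Riemann's existence theorem applies directly.
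\end{proof}

\section{Discrete orthogonality}\label{sec:orth}

The reduced divisors in $N^n_f$ are sets of critical points that satisfy a congruence. We count them with the characters of a cyclic group.

\begin{proposition}\label{prop:orth}
Let $\omega=e^{2\pi\mathrm{i}/q}$. Let $X$ be a finite set whose elements carry labels in $\mathbb{Z}/q$, the label $k$ occurring $n_k$ times. The number of $n$-element subsets of $X$ with label sum $\kappa$ is
\begin{equation}\label{eq:orth}
\frac1q\sum_{l=0}^{q-1}\omega^{-l\kappa}\,[t^n]\prod_{k=0}^{q-1}(1+\omega^{lk}t)^{n_k}.
\end{equation}
In particular, we have the following values.
\begin{enumerate}[a)]
\item For $q=2$, $n=3$, $\kappa=0$ and $n_0=n_1=h$, the number is $\frac13h(h-1)(2h-1)$.
\item For $q=n=4$, $\kappa=2$, $n_0=n_1=\lfloor d/2\rfloor$ and $n_2=n_3=\lfloor(d-1)/2\rfloor$, it is
\[\frac14\left(\binom{2d-2}4+\binom{d-1}2+2\Big\lfloor\frac{d-1}2\Big\rfloor\right).\]
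\end{enumerate}
\end{proposition}

\begin{proof}
The coefficient in \eqref{eq:orth} is the sum of $\omega^{ls}$ over all $n$-element subsets, where $s$ is the label sum. The average of $\omega^{l(s-\kappa)}$ over $l$ is $1$ if $s=\kappa$ and $0$ otherwise. This proves \eqref{eq:orth}.

In a), the products are $(1+t)^{2h}$ and $(1-t^2)^h$, and we get $\frac12\binom{2h}3$.

In b), put $m=\lfloor(d-1)/2\rfloor$. For $l=0$ and $l=2$, the products are $(1+t)^{2d-2}$ and $(1-t^2)^{d-1}$, and $\omega^{-2l}=1$. For odd $l$, the product is $(1-t^4)^m$ times a polynomial of degree at most two with constant term $1$. Its coefficient at $t^4$ is $-m$, and $\omega^{-2l}=-1$.
\end{proof}

\section{Hypersurfaces with many singularities}\label{sec:main}

We now combine the list of singular points with the ramification data and the counting formulas. Let $W(d)$ be the maximum of $w(S)$ over all normal surfaces $S\subset\PP^3$ of degree $d$ with log canonical singularities.

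\begin{theorem}\label{thm:main}
Let $d\geq4$, and let $h$ be an integer with $0\leq h\leq(d-4)/3$. There is a surface of degree $d$ in $\PP^3$ with exactly
\begin{equation}\label{eq:count}
h\binom d2+h(2h-1)\ \text{ cusps},\qquad\frac{h(h-1)(2h-1)}3\ \text{ ordinary triple points},
\end{equation}
and no other singularities. Furthermore,
\[W(d)=\tfrac23\,d^3+O(d^2).\]
\end{theorem}

For the largest $h$, the surface has about $d^3/6$ cusps and $2d^3/81$ triple points. They account for two thirds and one third of the bound \eqref{eq:miy}, respectively.

\begin{proof}
We take $f$ from Proposition~\ref{prop:data}~a), put $S=\C^3_f$ and go through Corollary~\ref{cor:list}. Critical points with free values do not occur in it.

The function $f$ has $h$ critical zeros, all of index $3$, and $d$ distinct poles. Hence i) gives $h\binom d2$ cusps.

In ii), we choose three of the $2h$ critical points with values $\pm1$, an even number of them with value $-1$. Each choice gives the singularity $x^3+y^3+z^3=0$. The number of choices is given by Proposition~\ref{prop:orth}~a).

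In iii), $a'$ is one of the $h$ critical points with value $1$, and $a$ is one of the other $2h-1$ critical points with value $\pm1$. This gives $h(2h-1)$ cusps. Case iv) does not occur. We have shown \eqref{eq:count}.

The surface $S$ is normal and log canonical, with
\[w(S)=\tfrac43\,h\,d(d-1)+\tfrac83\,h(2h-1)+3h(h-1)(2h-1).\]
For $\theta\in[0,1]$ and $h=\lfloor\theta(d-4)/3\rfloor$, this yields
\begin{equation}\label{eq:theta}
w(S)=\frac{4\theta+2\theta^3}9\,d^3+O(d^2).
\end{equation}
The choice $\theta=1$ gives $W(d)\geq\frac23d^3-O(d^2)$. The opposite inequality is \eqref{eq:miy}.
\end{proof}

For smooth surfaces in $\PP^3$, the Chern slope $K_S^2/e(S)$ tends to $1$ as the degree grows. With singularities, the whole range permitted by Miyaoka's inequality is reached.

\begin{corollary}
The limits of $K_S^2/\eorb(S)$ along sequences of normal log canonical surfaces in $\PP^3$ with degrees tending to infinity are exactly the numbers in $[1,3]$.
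\end{corollary}

\begin{proof}
By \eqref{eq:chern} and $0\leq w(S)\leq\frac23d(d-1)^2$, every limit lies in $[1,3]$. By \eqref{eq:theta}, the limit $9/(9-4\theta-2\theta^3)$ occurs for each $\theta\in[0,1]$. It runs continuously from $1$ to $3$.
\end{proof}

We turn to hypersurfaces whose singularities are all of the same type.

\begin{theorem}\label{thm:Aj}
Fix $j\geq3$. For every large $d$, there is a surface of degree $d$ in $\PP^3$ with $c_jd^3+O(d^2)$ singularities of type $A_j$ and no others, where
\[c_3=\frac5{32},\qquad c_j=\frac{9j+11}{16(j+1)^2}\quad\text{for }j\geq4.\]
\end{theorem}

These constants are larger than those in \eqref{eq:labs}. For $j=3$ we have $5/32>11/72$. For $j\geq4$, the difference is
\[\frac{3j^2-7j-16}{48j(j+1)^2}>0.\]
As $j\to\infty$, the fraction of Miyaoka's bound that is reached tends to $27/32$, compared with $3/4$ in \cite{Labs}.

\medskip

\begin{proof}
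We take $f$ from Proposition~\ref{prop:data}~b) with $k=j+1$ and apply Corollary~\ref{cor:list}. Item i) gives $d^3/(2k)+O(d^2)$ points of type $A_j$.

A product of three factors from $\{2,1/4\}$ equals $1$ only for the factors $2,2,1/4$. The points over $2$ have index $2$, so iii) and iv) do not occur. The points in ii) have the local equation $x^2+y^2+z^k=0$, and their number is $\frac12(d/2)^2\gamma_kd+O(d^2)$. In total we obtain the constant $\frac1{2k}+\frac{\gamma_k}8=c_j$.
\end{proof}

\begin{theorem}\label{thm:P4}
For every $d\geq3$, there is a hypersurface of degree $d$ in $\PP^4$ with exactly
\[\binom d2^2+\frac14\left(\binom{2d-2}4+\binom{d-1}2+2\Big\lfloor\frac{d-1}2\Big\rfloor\right)=\frac5{12}\,d^4+O(d^3)\]
nodes and no other singularities.
\end{theorem}

\begin{proof}
We take $f$ from Proposition~\ref{prop:data}~c) and apply Theorem~\ref{thm:char} to $\C^4_f$. All zeros and poles of $f$ are simple. Hence $Z^4_f$ consists of the $\binom d2^2$ divisors with two distinct zeros and two distinct poles. At each of them, the local equation is $y_1y_2=y_3y_4$.

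All critical points have index $2$. Hence a divisor in $N^4_f$ consists of four distinct critical points, and its local equation is $t_1^2+\ldots+t_4^2=0$. We give the label $k$ to the critical points over $\mathrm{i}^k\zeta$. Since $\zeta^4=-1$, four critical values have product $1$ if and only if their labels have sum $2$ modulo $4$. Proposition~\ref{prop:orth}~b) gives the count.
\end{proof}

Unlike Theorem~\ref{thm:main}, the last two theorems do not match the known upper bounds, which are $\frac{2(j+1)}{3j(j+2)}d^3$ by \eqref{eq:miy} and asymptotically $\frac{11}{24}d^4$ by \cite{Va}. We also do not decide whether \eqref{eq:miy} remains asymptotically sharp when only rational double points are allowed.

\section{Examples}\label{sec:ex}

\subsection{Explicit surfaces from a Latt\`es map}

For $d=4^r$, Riemann's existence theorem can be avoided. Let
\[g(z)=\frac{8z}{1+18z^2-27z^4},\qquad\text{so that}\qquad g(z)-1=\frac{(3z-1)^3(z+1)}{1+18z^2-27z^4}.\]
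The function $g$ is odd. Its critical points are $\infty$ and $\pm1/3$, all of index $3$. The preimage of $\{0,1,-1\}$ consists of these points and of $\{0,1,-1\}$ itself, which $g$ permutes.

By the chain rule, the $r$-th iterate $f$ of $g$ has only the critical values $0,1,-1$. Each of these three fibers consists of one unramified point and $h=(d-1)/3$ points of index $3$. The proof of Theorem~\ref{thm:main} applies with this $h$. Thus
\[\Res(c,u)=\Res(c,v),\qquad f=u/v,\]
is a surface $S$ over $\mathbb{Q}$ with the singularities \eqref{eq:count}. The first values are as follows.
\[
\begin{array}{r|r|r|r|r}
d&\text{cusps}&\text{triple points}&w(S)&\frac23d(d-1)^2\\[2pt]\hline
4&7&0&56/3&24\\
16&645&60&2260&2400\\
64&43197&5740&166852&169344
\end{array}
\]

\subsection{The underlying ball quotient}

This subsection explains the choice of the data and is not used in any proof. The function $g$ describes the doubling map of the elliptic curve $E:y^2=x^3+1$ in the coordinate $z=1/y$. Its iterates are therefore related to $E$ as the Chebyshev polynomials are related to the circle.

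Consider the divisor $B\subset E^3$ given by $y_1y_2y_3=1$. The local computation of Section~\ref{sec:char} shows that $B$ has $27$ cusps and $4$ ordinary triple points. A smooth divisor in its class has $K^2=e=6\cdot3^3=162$. Hence
\[K_B^2=162,\qquad\eorb(B)=162-27\cdot\tfrac83-4\cdot9=54.\]
This is the case of equality in Miyaoka's inequality, which characterizes ball quotients \cite{KNS}. The data in Proposition~\ref{prop:data}~a) were chosen to match the Deligne--Mostow lattice \cite{DM} with weights $(\frac13,\frac13,\frac13,\frac12,\frac12)$. The use of the curve $E$ to construct ball quotients goes back to Hirzebruch \cite{Hi}.

\subsection{Nodal threefolds of small degree}

The data in Proposition~\ref{prop:data}~c) were suggested by Varley's abelian fourfold \cite{Var}, whose theta divisor has $10$ nodes and self-intersection number $24$. The resulting hypersurfaces have more nodes than those built from two folding polynomials already in degree $7$.
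\[
\begin{array}{l|r|r|r|r}
d&7&8&9&10\\\hline
\text{Chmutov \cite{Ch}, Escudero \cite{Es1}}&566&1029&1738&2745\\
\text{Theorem \ref{thm:P4}}&570&1041&1760&2801
\end{array}
\]

\begin{thebibliography}{99}

\bibitem{BLS} S.~Breske, O.~Labs, D.~van Straten, Real line arrangements and surfaces with many real nodes, arXiv:math/0507234.

\bibitem{Ch} S.~V.~Chmutov, Examples of projective surfaces with many singularities, J. Algebraic Geom. 1 (1992), 191--196.

\bibitem{DM} P.~Deligne, G.~D.~Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem{DE} P.~Dencker, W.~Erb, A unifying theory for multivariate polynomial interpolation on general Lissajous-Chebyshev nodes, arXiv:1711.00557.

\bibitem{EPS} S.~Endra{\ss}, U.~Persson, J.~Stevens, Surfaces with triple points, J. Algebraic Geom. 12 (2003), 367--404.

\bibitem{Es1} J.~G.~Escudero, A construction of algebraic surfaces with many real nodes, arXiv:1107.3401.

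\bibitem{Es2} J.~G.~Escudero, Some lower bounds for the maximal number of A-singularities in algebraic surfaces. II, arXiv:2604.15060.

\bibitem{Hi} F.~Hirzebruch, Chern numbers of algebraic surfaces: an example, Math. Ann. 266 (1984), 351--356.

\bibitem{KNS} R.~Kobayashi, S.~Nakamura, F.~Sakai, A numerical characterization of ball quotients for normal surfaces with branch loci, Proc. Japan Acad. Ser. A 65 (1989), 238--241.

\bibitem{Labs} O.~Labs, Dessins d'enfants and hypersurfaces with many $A_j$-singularities, J. London Math. Soc. 74 (2006), 607--622.

\bibitem{LZ} S.~K.~Lando, A.~K.~Zvonkin, Graphs on Surfaces and Their Applications, Springer, 2004.

\bibitem{Lan} A.~Langer, Logarithmic orbifold Euler numbers of surfaces with applications, Proc. London Math. Soc. 86 (2003), 358--396.

\bibitem{Mi} Y.~Miyaoka, The maximal number of quotient singularities on surfaces with given numerical invariants, Math. Ann. 268 (1984), 159--171.

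\bibitem{Va} A.~N.~Varchenko, On semicontinuity of the spectrum and an upper bound for the number of singular points of projective hypersurfaces, Soviet Math. Dokl. 27 (1983), 735--739.

\bibitem{Var} R.~Varley, Weddle's surfaces, Humbert's curves, and a certain 4-dimensional abelian variety, Amer. J. Math. 108 (1986), 931--951.

\bibitem{Wa} J.~Wahl, Miyaoka--Yau inequality for normal surfaces and local analogues, Contemp. Math. 162 (1994), 381--402.

\end{thebibliography}

\end{document}
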